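# Equidistribution of Kneser neighbors in large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Start from the lattice $\mathbb Z^n$, or from the even unimodular lattice $D_n^+$, and take successive random Kneser neighbors at primes $p_1,\dots,p_k$. We show that the resulting class becomes equidistributed in its genus when $d=p_1\cdots p_k$ reaches $n^{n/4}e^{O(n)}$, and not before. In particular, the $p$-neighbor walk has a cutoff at time $\frac n4\log_p n$, and almost every unimodular lattice has farness $n^{n/4}e^{O(n)}$ in the sense of Chenevier.

These results follow from a density theorem of Sarnak–Xue type that is uniform in the rank. Its main ingredient is a bound for the number of rational orthogonal matrices of bounded height, obtained from a theta integral for the dual pair $\mathrm O_n,\mathrm{Sp}_{2g}$.

## 1. Introduction

**1.1** Two unimodular lattices are $p$-neighbors if their intersection has index $p$ in each. Kneser [K] showed that iterating this construction produces every class in the genus. Hsia and Jöchner [HJ] showed that one step suffices for infinitely many $p$. Chenevier and Lannes [CL] counted the neighbors in each class for even lattices of rank at most 24. Chenevier [C1] then proved that, for fixed rank $n>4$, the proportion of $p$-neighbors in a given class equals its normalized mass up to $O(1/p)$.

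These theorems leave open how large $p$ must be in terms of $n$. A closely related quantity is the *farness* of a unimodular lattice $L$, the least $d$ such that $L$ is isometric to a cyclic $d$-neighbor of $\mathbb Z^n$. Chenevier introduced it in ([C2], Section 1.3), noting that it is hard to predict and that equidistribution in fixed rank gives no information on it.

The known method is the spectral gap ([COU], [C1]). The mass of the genus is $n^{n^2/4}e^{O(n^2)}$, and the largest nontrivial normalized eigenvalue is about $1/p$. So this method requires $\log p$ to be of order $n^2\log n$. We prove that the true threshold is
$$\log p=\tfrac n4\log n+O(n),$$
and that the same formula gives the logarithm of the farness of almost every lattice.

**1.2** Cutoff is known for Ramanujan graphs and complexes ([LP], [LLP]). Neighbor graphs are far from Ramanujan, because of the theta lifts from symplectic groups of small rank. The idea of replacing the Ramanujan bound by a density estimate, proved by counting, goes back to Sarnak and Xue [SX]. It was applied to cutoff by Golubev and Kamber [GK]. In those works the group is fixed. Here its rank grows, and we need control of all constants.

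We count rational orthogonal matrices by the Cayley transform and Poisson summation. This is a truncated form of the Fourier expansion of the Eisenstein series in the doubling method [PR]. The dual sum runs over integral skew-symmetric matrices. We majorize its terms of rank $2g$ by an integral of Siegel–Weil type over the symplectic lattices of rank $2g$. The reverse Minkowski theorem [RS] then reduces this integral to zeta integrals for the groups $\mathrm{GL}_r$. Arthur's classification enters only afterwards, to compare Hecke eigenvalues at different primes.

**1.3** Section 2 contains the statements. The theta integral is estimated in Section 3, and the counting theorem is proved in Section 4. Section 5 contains local estimates for Hecke operators. In Section 6 we combine them to prove the density and equidistribution theorems.

## 2. Main results

**2.1 Notation.** Throughout, $n$ exceeds a suitable absolute constant. The letters $c,C$ denote positive absolute constants that may change from line to line. Constants implied by $O(\cdot)$ are also absolute. We treat two cases together.

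- *Odd case:* $L_0=\mathbb Z^n$, and the *admissible* primes are the odd primes.
- *Even case:* $8\mid n$, $L_0=D_n^+$, and all primes are admissible. This lattice is a 2-neighbor of $\mathbb Z^n$.

Let $\mathcal X$ be the set of isometry classes in the genus of $L_0$, that is, of all odd (resp. even) positive definite unimodular lattices of rank $n$. Set
$$m=\sum_{L\in\mathcal X}|\mathrm O(L)|^{-1},\qquad \mu(L)=\frac1{m\,|\mathrm O(L)|}.$$
Write $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$, $\xi(s)=\Gamma_{\mathbb R}(s)\zeta(s)$ and $M_n=\prod_{j=1}^n\Gamma_{\mathbb R}(j)$. The mass formula ([CS], Chapter 16) and Stirling's formula give
$$m=e^{O(n)}M_n=n^{n^2/4}e^{O(n^2)}.\tag{1}$$

For unimodular $L,L'\subset\mathbb Q^n$ put $D(L,L')=[L+L':L]$. This function is symmetric and satisfies $D(L,L'')\le D(L,L')D(L',L'')$. We call $L'$ a *cyclic $d$-neighbor* of $L$ if $(L+L')/L\cong\mathbb Z/d$.

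If $d=p^a$ with $p$ admissible, the map $L'\mapsto d(L+L')/dL$ identifies these neighbors with the isotropic lines of $L/dL$ (cf. [CL], Section 3.1, and [C2]). Their number is $\deg(d)=p^{(a-1)(n-2)}\deg(p)$, where
$$\deg(p)=1+p+\dots+p^{n-2}+\eta\, p^{n/2-1},\qquad \eta\in\{0,\pm1\}.$$
In particular, $d^{n-2}\le\deg(d)\le d^n$.

**2.2 Equidistribution.** Let $p_1,\dots,p_k$ be admissible primes, not necessarily distinct. For $i=1,\dots,k$ choose $L_i$ uniformly among the $p_i$-neighbors of $L_{i-1}$. Let $\nu$ be the law of the class of $L_k$, and put $d=p_1\cdots p_k$.

**Theorem 1.** *There are absolute constants $c,C>0$ with the following properties.*

*1) The total variation distance satisfies*
$$\|\nu-\mu\|_{TV}\ \ge\ 1-\Big(\frac{d}{(cn)^{n/4}}\Big)^n .$$

*2) If $d\ge (Cn)^{n/4}$, then*
$$2\|\nu-\mu\|_{TV}\ \le\ \Big\|\frac\nu\mu-1\Big\|_{L^2(\mu)}\ \le\ \Big(\frac{(Cn)^{n/4}}{d}\Big)^{1-1/\sqrt n}.$$

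The case $k=1$ gives the threshold for a single neighbor step. The theorem also has the following consequences.

**Corollary 1.** *Fix an admissible prime $p$ and $0<\varepsilon<1$. As $n\to\infty$, the $p$-neighbor walk from $L_0$ first comes within total variation distance $\varepsilon$ of $\mu$ after $\frac n4\log_p n+O(n)$ steps.*

**Corollary 2.** *Outside a subset of $\mathcal X$ of $\mu$-measure at most $2^{1-n}$, one has*
$$(cn)^{n/4}\le \operatorname{far}(L)\le (Cn)^{n/4}.$$

**2.3 Density.** Choose an orthonormal basis $\mathcal B$ of $L^2(\mathcal X,\mu)$ containing the function $1$ and consisting of eigenfunctions of the spherical Hecke algebras at all admissible primes. Let $\lambda_f(p^a)$ be the eigenvalue on $f$ of *averaging* over cyclic $p^a$-neighbors. This operator is self-adjoint, so $\lambda_f(p^a)$ is real.

Let $s_p(f)$ be the Satake parameter of $f$ in the standard representation of the $L$-group. It is a multiset of $n'=2\lfloor n/2\rfloor$ complex numbers, and
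$$\lambda_f(p)=\frac{p^{n/2-1}}{\deg(p)}\sum_{z\in s_p(f)}z.\tag{2}$$

We use the following consequence of Arthur's classification [A], deduced for definite orthogonal groups by Taïbi ([C1], Appendix). For each $f\in\mathcal B$ there are self-dual unitary cuspidal representations $\pi_i$ of $\mathrm{GL}_{n_i}$ over $\mathbb Q$, and integers $d_i\ge1$ with $\sum n_id_i=n'$, such that:

- **A1)** At every admissible $p$ the $\pi_i$ are unramified, and $s_p(f)$ consists of the numbers $\alpha\,p^{(d_i-1)/2-j}$. Here $\alpha$ runs over the Satake parameters of $\pi_{i,p}$ and $0\le j<d_i$.
- **A2)** If $n_i=1$, then $d_i\equiv n-1 \pmod 2$.

*Remark 1.* Property A1) is often stated only for almost all $p$. To obtain it at every admissible $p$, apply the stabilized trace formula to test functions that are spherical at those primes. By the fundamental lemma, their transfers are spherical or zero there. By the stable multiplicity formula ([A], Theorem 4.1.2), the contribution of a parameter is a combination of its stable characters. On spherical functions at $p$, these vanish unless the parameter is unramified at $p$. In that case they evaluate the Satake transform at the class in A1).

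**Definition 1.** The *depth* of $f$ is $g(f)=\frac12(n-1-\max_i d_i)$. For $g\in\frac12\mathbb Z$ set
$$W_g=\sum_{f\in\mathcal B,\ g(f)=g}|f(L_0)|^2.$$

We will see that a form of depth $g$ has eigenvalues of size at most about $p^{-g}$. Theorem 1 then follows from the next estimate.

**Theorem 2.** *For all $g\ge1$ one has $W_g\le (Cn)^{gn/2}$.*

**2.4 Rational orthogonal matrices.** For a rational $n\times n$ matrix $Y$ set $D(Y)=[\mathbb Z^n+Y\mathbb Z^n:\mathbb Z^n]$. Let $\mathcal N(X)$ be the number of $\gamma\in\mathrm O_n(\mathbb Q)$ with $D(\gamma)\le X$. Theorem 2 rests on the following bound, whose proof does not use Arthur's classification.

**Theorem 3.** *For all $X\ge1$,*
$$\mathcal N(X)\le C^n\log(2X)\,\frac{X^{n-1}}{M_n}\sum_{g=0}^{\lfloor n/2\rfloor}\Big(\frac{(Cn)^{n/2}}{X}\Big)^{g}.$$

*Remark 2.* The upper bound in Theorem 1 is proved for the starting lattices $L_0$ above. We do not determine the mixing time from the worst starting lattice, nor the maximal farness.

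## 3. A theta integral for the dual pair $\mathrm O_n,\mathrm{Sp}_{2g}$

In this section $g$ is an integer with $1\le g\le n/2$.

**3.1** For a Euclidean lattice $P$ write $v(P)$ for its covolume in its span, with $v(0)=1$. Quotients by primitive sublattices carry the quotient metric. Set
$$\theta(P)=\sum_{x\in P}e^{-|x|^2/8},\qquad \Theta_k(P)=\sum_{\substack{x_1,\dots,x_k\in P\\ \text{spanning }P\otimes\mathbb R}}e^{-\sum|x_i|^2/8}.$$
By Poisson summation, a Gaussian sum over a translate of a lattice is at most the sum over the lattice. Hence, for primitive $P'\subset P$,
$$\theta(P)\le\theta(P')\,\theta(P/P'),\qquad \Theta_k(P)\le\theta(P')^k\,\Theta_k(P/P').\tag{3}$$
Call $P$ *weakly stable* if all its sublattices have covolume at least 1, and *stable* if moreover $v(P)=1$.

**Lemma 1.** *A weakly stable lattice $P$ of rank $r$ satisfies $\theta(P)\le C^r$.*

*Proof.* Regev and Stephens-Davidowitz ([RS], Theorem 6.7) bound the covering radius of a stable lattice by $C\sqrt r$ times the largest isotropic constant in dimension $r$. Isotropic constants are uniformly bounded, by Klartag and Lehec [KL].

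So if $P$ is stable, its Voronoi cell $V$ has volume 1 and lies in a ball of radius $C\sqrt r$. For $y\in x+V$ we get $e^{-|x|^2/8}\le C^re^{-|y|^2/16}$. Integrating over $y$ and summing over $x$ proves the stable case.

In general, the quotients of the Harder–Narasimhan filtration of $P$ are stable lattices dilated by factors at least 1. Apply (3). $\square$

**3.2** Let $J$ be the standard symplectic matrix of size $2g$. Put $G=\mathrm{Sp}_{2g}(\mathbb R)$ and $\Gamma=\mathrm{Sp}_{2g}(\mathbb Z)$. Normalize Haar measure on $G$ so that $\mathfrak{sp}_{2g}(\mathbb Z)$ has covolume 1 in the Lie algebra. By Siegel's volume formula, $\operatorname{vol}(\Gamma\backslash G)=\prod_{i=1}^g\zeta(2i)\le C$. Write $\mathbb E$ for the mean over the symplectic lattices $\Lambda=\mathbb Z^{2g}h$, $h\in\Gamma\backslash G$.

For a matrix, $|\cdot|$ is the Hilbert–Schmidt norm and $\|\cdot\|$ the operator norm. Normalize Haar measure on $\mathrm{GL}_r(\mathbb R)$ by
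$$\int e^{-\pi|a|^2}|\det a|^s\,da=\prod_{j=0}^{r-1}\Gamma_{\mathbb R}(s-j).$$
It induces a measure $dP$ on the space of lattices in $\mathbb R^r$, invariant under duality $P\mapsto P^*$. Unfolding gives, for $s>r$,
$$\int\Theta_r(P)\,v(P)^s\,dP=(8\pi)^{rs/2}\prod_{j=0}^{r-1}\xi(s-j).\tag{4}$$

The next lemma is a case of the mean value formula of Siegel and Weil [W]. We recall the computation because we need the constant.

**Lemma 2.** *Let $1\le r\le g$, and let $\phi\ge0$ be a measurable function of the isometry class of a lattice of rank $r$. With $U$ running over the primitive isotropic sublattices of $\Lambda$ of rank $r$,*
$$\mathbb E\sum_U\phi(U)=\prod_{j=0}^{r-1}\xi(2g-2j)^{-1}\int\phi(P)\,v(P)^{2g-r+1}\,dP.$$

*Proof.* Let $Z$ be the variety of real $r\times2g$ matrices $z$ of rank $r$ with $zJz^t=0$. Equip it with the Leray measure of these $r(r-1)/2$ equations.

The bases of primitive isotropic sublattices of $\mathbb Z^{2g}$ of rank $r$ form one $\Gamma$-orbit in $Z$. The stabilizer is an extension of $\mathrm{Sp}_{2g-2r}$ by a unipotent group. By unfolding, the mean of the sum of a function $\Phi$ over such bases in $\Lambda$ is $\prod_{j<r}\zeta(2g-2j)^{-1}\int_Z\Phi$.

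Suppose $\Phi$ depends only on $zz^t$. By $\mathrm{GL}_r$-equivariance,
$$\int_Z\Phi(zz^t)=b\int_{\mathrm{GL}_r(\mathbb R)}\Phi(aa^t)\,|\det a|^{2g-r+1}\,da$$
for some constant $b$. To find it, take the Gaussian $e^{-\pi|z|^2}$ and integrate row by row. The equations on row $j+1$ contribute the inverse volume of the first $j$ rows. The component of row $j+1$ orthogonal to those rows ranges over a space of dimension $2g-2j$. So the left side is
$$\prod_{j=0}^{r-1}\int_{\mathbb R^{2g-2j}}|y|^{j+1-r}e^{-\pi|y|^2}dy=\prod_{j=0}^{r-1}\frac{\Gamma_{\mathbb R}(2g-r+1-j)}{\Gamma_{\mathbb R}(2g-2j)}.$$
Thus $b=\prod_{j<r}\Gamma_{\mathbb R}(2g-2j)^{-1}$. $\square$

**Proposition 1.** *One has $\mathbb E\,\Theta_n(\Lambda)\le C^{gn}\,n^{gn/2-g^2}$.*

*Proof.* **Step 1.** Among the sublattices of $\Lambda$ of least covolume, choose $U$ of least rank $r$. It is primitive, and may be zero. Let $U^\perp$ be its symplectic orthogonal in $\Lambda$.

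Since $J$ maps $\Lambda$ isometrically onto its dual, $\Lambda/U^\perp\cong U^*$ and $v(U^\perp)=v(U)$. The inequality
$$v(U\cap U^\perp)\,v(U+U^\perp)\le v(U)\,v(U^\perp)$$
shows that $U\cap U^\perp$ also has least covolume. Hence $U$ is isotropic.

By minimality, $v(U)\le1$ and $U^\perp/U$ is weakly stable. The lattice $U^*$ is weakly stable too, since its primitive sublattices have covolumes $v(U')/v(U)$ with $U'\subset U$. Poisson summation gives $\theta(U)\le C^r\theta(U^*)/v(U)$. By (3) and Lemma 1, it follows that $\theta(U^\perp)\le C^g/v(U)$.

Every spanning tuple in $U^*$ contains $r$ independent vectors, so
$$\Theta_n(U^*)\le\binom nr\theta(U^*)^{n-r}\,\Theta_r(U^*).$$
Using (3) again and $v(U)\le1$, we obtain
$$\Theta_n(\Lambda)\le C^{gn}\,v(U)^{-n-2}\,\Theta_r(U^*).$$
For $r=0$ the right side is $C^{gn}$.

**Step 2.** Sum this bound over all primitive isotropic $U$, and apply Lemma 2 and (4) with $s=n-2g+r+1>r$. This gives
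$$\mathbb E\,\Theta_n(\Lambda)\le C^{gn}\sum_{r=0}^g\ \prod_{j=0}^{r-1}\frac{\xi(n-2g+r+1-j)}{\xi(2g-2j)}.$$
All arguments of $\xi$ lie in $[2,n]$, where $\xi(a)=n^{a/2}e^{O(n)}$. Therefore the $r$-th term is at most $C^{gn}n^{e(r)}$, with
$$e(r)=\frac{rn}2-2gr+\frac{3r^2}4.$$
This function is convex. Its endpoint values are $e(0)=0$ and $e(g)=gn/2-5g^2/4$, and both are at most $gn/2-g^2$. $\square$

**3.3** For a finite abelian group $B$ put $B^\vee=\operatorname{Hom}(B,\mathbb Q/\mathbb Z)$, and equip $B\oplus B^\vee$ with its standard alternating form. Every finite abelian group with a nondegenerate alternating form has this shape. Let $\ell(B)$ be the number of Lagrangian subgroups of $B\oplus B^\vee$.

Let $T$ be an integral skew-symmetric $n\times n$ matrix of rank $2g$. Write
$$T=\sum_{i=1}^g t_i(a_ib_i^t-b_ia_i^t),\qquad \sigma(T)=\sum t_i,\tag{5}$$
where $t_i>0$ and the vectors $a_i,b_i$ are orthonormal. The form $T^{-1}$ on the image of $T$ induces a nondegenerate alternating form on the torsion of $\operatorname{coker}T$. So
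$$\operatorname{coker}T\cong\mathbb Z^{n-2g}\oplus B_T\oplus B_T^\vee$$
for a finite group $B_T$. With $P_T=\mathbb Z^n\cap T\mathbb Q^n$, we have
$$|B_T|=\frac{\prod t_i}{v(P_T)}\le\prod t_i\le e^{\sigma(T)/2}.\tag{6}$$

**Proposition 2.** *The sum $R_g=\sum_{\operatorname{rk}T=2g}\ell(B_T)\,e^{-\sigma(T)}$ satisfies $R_g\le(Cn)^{gn/2}$.*

*Proof.* Let $\mathcal M$ be the set of integral $n\times2g$ matrices of rank $2g$. The $\Gamma$-orbits of $x\in\mathcal M$ with $xJx^t=T$ correspond, via $x\mapsto x\mathbb Z^{2g}$, to the sublattices of $P_T$ that are self-dual for $T^{-1}$. These correspond in turn to the Lagrangians of $P_T/T\mathbb Z^n$. Hence
$$R_g=\sum_{x\in\mathcal M/\Gamma}e^{-\sigma(xJx^t)}.$$

Given $x$, write $T=xJx^t$ as in (5). The matrix $y$ with columns $\sqrt{t_i}\,a_i$ and $\sqrt{t_i}\,b_i$ also satisfies $yJy^t=T$. So $y=xh_x$ for some $h_x\in G$, and $|xh_x|^2=2\sigma(T)$.

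Put $\Omega=\{h\in G:\|h\|\le2\}$. For $h\in h_x\Omega$ we have $|xh|^2\le8\sigma(T)$. Since $\Gamma$ acts freely on $\mathcal M$,
$$\operatorname{vol}(\Omega)\,R_g\le\sum_{x\in\mathcal M/\Gamma}\int_Ge^{-|xh|^2/8}\,dh=\operatorname{vol}(\Gamma\backslash G)\,\mathbb E\,\Theta_n(\Lambda).$$

It remains to bound $\operatorname{vol}(\Omega)$ from below. The exponential embeds the ball $\|Y\|\le1/4$ of the Lie algebra into $\Omega$, with Jacobian at least $C^{-g^2}$. Choose the $g(2g+1)$ free entries of $Y$ independently and uniformly in $[-c/\sqrt g,c/\sqrt g]$. For small $c$, the standard norm bound for random matrices gives $\|Y\|\le1/4$ with probability at least $1/2$. Thus $\operatorname{vol}(\Omega)\ge(Cg)^{-g^2}$, and Proposition 1 finishes the proof. $\square$

We also set $R_0=1$.

## 4. Counting rational orthogonal matrices

**4.1** Write $\operatorname{Alt}(R)$ for the alternating $n\times n$ matrices over $R$. Use the pairing $\langle T,A\rangle=\sum_{i<j}T_{ij}A_{ij}$, and Lebesgue measure in the entries above the diagonal. Let $A_0\in\operatorname{Alt}(\mathbb Z)$ have all these entries equal to 1. Set
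$$F(A)=\det(1+A_0+2A)^{1-n},\qquad \widehat F(T)=\int F(A)\,e^{-2\pi i\langle T,A\rangle}\,dA.$$
For real skew-symmetric $Y$ we have $\det(1+Y)\ge1$ and $\|(1+Y)^{-1}\|\le1$.

**Lemma 3.** *i) One has $\widehat F(0)=2^{-(n-1)^2}/M_n$.*

*ii) If $T$ has rank $2g$, then $|\widehat F(T)|\le4^{gn}e^{-\pi\sigma(T)/2}\,\widehat F(0)$.*

*Proof.* i) Let $Y$ be skew-symmetric of size $i+1$, with upper left block $Y'$ of size $i$ and last column $(y,0)$. Then
$$\det(1+Y)=\det(1+Y')\,\big(1+y^t(1-Y'^2)^{-1}y\big).$$
Since $\det(1-Y'^2)=\det(1+Y')^2$,
$$\int_{\mathbb R^i}\det(1+Y)^{-i}\,dy=\det(1+Y')^{1-i}\,\frac{\pi^{i/2}\Gamma(i/2)}{\Gamma(i)}=\det(1+Y')^{1-i}\,\frac{2^{1-i}}{\Gamma_{\mathbb R}(i+1)}.$$
Iterate for $i=n-1,\dots,1$. The substitution $Y=A_0+2A$ contributes a further factor $2^{-n(n-1)/2}$.

ii) Let $T_0$ be obtained from (5) by replacing each $t_i$ by 1. It has rank $2g$ and norm at most 1, and $\langle T,T_0\rangle=\sigma(T)$. For $0\le\tau\le1/2$,
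$$|\det(1+Y-i\tau T_0)|=\det(1+Y)\,\big|\det\big(1-i\tau(1+Y)^{-1}T_0\big)\big|\ge4^{-g}\det(1+Y).$$
We may therefore move the contour in $\int\det(1+Y)^{1-n}e^{-\pi i\langle T,Y\rangle}dY$ by $-iT_0/2$, along each line parallel to $T_0$. Taking absolute values gives the bound. $\square$

For bounded $A'$, the ratio $F(A+A')/F(A)$ is bounded independently of $A$. So the periodization of $F$ is continuous. By Lemma 3 its Fourier series converges absolutely, and hence at every point
$$\sum_{A'\in\operatorname{Alt}(\mathbb Z)}F(A+A')=\sum_{T\in\operatorname{Alt}(\mathbb Z)}\widehat F(T)\,e^{2\pi i\langle T,A\rangle}.\tag{7}$$

**4.2** For a finite abelian group $H$, let $\mathrm{Sp}(H)$ be the group of automorphisms of $H\oplus H^\vee$ preserving the form. Put $\kappa(H)=\prod_q(1-q^{-2})^{-\dim H/qH}$, the product being over primes. Decomposing $H$ into cyclic groups and using Mertens' theorem, we get
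$$\sum_{|H|\le Z}\frac{\kappa(H)}{|H|}\le\prod_{q\le Z}\prod_{i\ge1}\Big(1-\frac{q^{-i}}{1-q^{-2}}\Big)^{-1}\le C\log(2Z).\tag{8}$$
Here $H$ runs over isomorphism classes.

**Lemma 4.** *For finite abelian groups $B$ and $H$,*
$$\frac{|\operatorname{Hom}(B,H)|^2}{|\mathrm{Sp}(H)|}\le\frac{\kappa(H)}{|H|^{3}}\,|B|\,\ell(B).$$

*Proof.* We may assume that both are $q$-groups. Write $H=\bigoplus_j\mathbb Z/q^{e_j}$ with $e_1\ge e_2\ge\cdots$. Put $h_i=\dim q^{i-1}H/q^iH$, and define $b_i$ similarly for $B$.

At least $(1-q^{-2})|H|^4q^{-e_1}$ pairs in $H\oplus H^\vee$ have pairing $q^{-e_1}$. Each spans a hyperbolic summand, whose complement has the same shape with $e_1$ removed. By induction,
$$\kappa(H)\,|\mathrm{Sp}(H)|\ge q^{\sum_j(4j-1)e_j}=q^{\sum_i(2h_i^2+h_i)}.$$
Graphs of symmetric maps $B\to B^\vee$ are Lagrangian, so $\ell(B)\ge q^{\sum b_i(b_i+1)/2}$. Also $|\operatorname{Hom}(B,H)|=q^{\sum b_ih_i}$.

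It now suffices to check that $2h(b+1-h)\le b(b+3)/2$ for all integers $b,h\ge0$. For $b=0$ the left side is nonpositive. For $b\ge1$ it is at most $(b+1)^2/2\le b(b+3)/2$. $\square$

A matrix $A\in\operatorname{Alt}(\mathbb Q)$ defines an alternating $\mathbb Q/\mathbb Z$-valued form on $\mathbb Z^n$. Say that $A$ has *type $H$* if the quotient by the radical is isomorphic to $H\oplus H^\vee$. In this case $D(A)=|H|^2$.

**Proposition 3.** *For every finite abelian group $H$,*
$$\sum_{A\text{ of type }H}F(A)\le\kappa(H)\,|H|^{2n-3}\,\widehat F(0)\sum_{g=0}^{\lfloor n/2\rfloor}\frac{4^{gn}R_g}{|H|^{2g}}.$$

*Proof.* To $u\in H^n$ and $w\in(H^\vee)^n$ attach the class modulo $\operatorname{Alt}(\mathbb Z)$ with entries $A_{ij}=w_j(u_i)-w_i(u_j)$. Each class of type $H$ arises from at least $|\mathrm{Sp}(H)|$ pairs $(u,w)$.

Sum the nonnegative function (7) over all pairs. We have $\langle T,A\rangle=\sum_jw_j(\sum_iT_{ij}u_i)$. So the sum of $e^{2\pi i\langle T,A\rangle}$ over $w$ is $|H|^n$ if $u$ factors through $\operatorname{coker}T$, and zero otherwise. This gives
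$$\sum_{A\text{ of type }H}F(A)\le\frac{|H|^n}{|\mathrm{Sp}(H)|}\sum_T|\widehat F(T)|\,|H|^{n-\operatorname{rk}T}\,|\operatorname{Hom}(B_T,H)|^2.$$
By Lemma 3 and (6), $|\widehat F(T)|\,|B_T|\le4^{gn}e^{-\sigma(T)}\widehat F(0)$ when $T$ has rank $2g$. Now apply Lemma 4. $\square$

**4.3** *Proof of Theorem 3.* The number $D(Y)$ depends only on $Y$ modulo integral matrices, and
$$D(Y\pm Y')\le D(Y)D(Y'),\qquad D(Y^{-1})=|\det Y|\,D(Y).$$
The second formula follows from $\mathbb Z^n+Y\mathbb Z^n=Y(\mathbb Z^n+Y^{-1}\mathbb Z^n)$.

We first count those $\gamma$ with $X/2<D(\gamma)\le X$. As in [LO], we change signs before taking the Cayley transform. The mean of $\det(1+\epsilon\gamma)$ over diagonal sign matrices $\epsilon$ equals 1, and $D(\epsilon\gamma)=D(\gamma)$. At the cost of a factor $2^n$, we may thus assume $\det(1+\gamma)\ge1$.

Since $\gamma$ is orthogonal, there is $A\in\operatorname{Alt}(\mathbb Q)$ with
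$$Y:=(1+\gamma)^{-1}=A+\tfrac12(1+A_0),$$
and $A$ determines $\gamma$. Let $H$ be the type of $A$. All entries of $\frac12(1+A_0)$ are congruent to $\frac12$ modulo $\mathbb Z$. Hence $|H|^2/2\le D(Y)\le2|H|^2$. Moreover,
$$D(\gamma)=D(Y)\det Y,\qquad \det Y=2^{-n}\det(1+A_0+2A)\in[2^{-n},1].$$
It follows that
$$X/4<|H|^2\le2^{n+1}X,\qquad 1\le(2^{n+1}X)^{n-1}\,|H|^{2-2n}F(A).$$

Sum the last inequality over $A$ and $H$, using Proposition 3 and Lemma 3 i). The number of our $\gamma$ is at most
$$8^n\,\frac{X^{n-1}}{M_n}\sum_{|H|^2\le2^{n+1}X}\frac{\kappa(H)}{|H|}\ \sum_g\Big(\frac{4^{n+1}}X\Big)^gR_g.$$
By (8) and Proposition 2, this has the required form. Finally, sum over $X,X/2,X/4,\dots$. This costs only a constant factor, because every exponent $n-1-g$ is at least 1. $\square$

## 5. Local estimates for Hecke operators

**5.1** We begin with the consequences of A1) and A2).

**Lemma 5.** *Let $f\in\mathcal B$ be nonconstant of depth $g$, and let $p$ be admissible. Then $g\ge1$, and the following hold.*

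*i) $|\lambda_f(p)|\le n\,p^{1/2-g}$.*

*ii) If $g\le n/10$, then $\lambda_f(p)=\chi(p)\,p^{-g}(1+O(2^{-n/4}))$ for a Dirichlet character $\chi$ modulo 8.*

*iii) $|\lambda_f(p)|\le p^{-g(1-1/\sqrt n)}$.*

*Proof.* By Jacquet and Shalika [JS], the Satake parameters of $\pi_{i,p}$ have modulus at most $p^{1/2}$. With (2), this gives i).

Suppose $g\le n/10$. The largest $d_i$ equals $n-1-2g>n/2$, so the corresponding $\pi_i$ is a character $\chi$. It is self-dual and unramified outside 2, hence defined modulo 8. By A2), $g$ is a nonnegative integer. There are at most $2g+1$ other entries in $s_p(f)$, each of modulus at most $p^{g+1/2}$. Thus
$$\deg(p)\,\lambda_f(p)=\chi(p)\sum_{j=g}^{n-2-g}p^j+O(np^{n/2+g})=\chi(p)\,p^{-g}\deg(p)+O(np^{n/2+g}).$$
This proves ii).

If $g=0$, then all the $\pi_i$ are characters modulo 8, and (2) gives $\lambda_f(17)=1$. The genus is a single spinor genus, so its 17-neighbor graph is connected [K]. Then $f$ would be constant. Hence $g\ge1$.

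Since $n$ is large, iii) follows from i) when $g>n/10$, and from ii) otherwise. $\square$

**5.2** The orthogonal group of $L_0$ is split over $\mathbb Z_5$, because $-1$ is a square there. At this prime we bound eigenvalues from below, by a variant of Turán's power sum argument.

**Lemma 6.** *Let $f\in\mathcal B$ have depth $g<n/2-1$. For every $a\ge1$ there is $b$ with $a\le b<a+n$ and*
$$|\lambda_f(5^b)|\ge4^{-n}\,5^{-gb}.$$

*Proof.* Macdonald's formula [M] for the coweight $(b,0,\dots,0)$ reads
$$\lambda_f(5^b)=\frac{5^{n-2}}{\deg(5)}\,5^{-b(n/2-1)}\,S_b,\qquad S_b=\sum_{z\in s_5(f)}z^b\,{\prod_w}'\ \frac{z-w/5}{z-w}.$$
The product runs over the entries of $s_5(f)$ other than $z$. For even $n$ the partner $z^{-1}$ is also omitted. Each $S_b$ is a Laurent polynomial in the parameters.

Fix an entry $z$, and expand the product over all the other entries as $\prod_{w}(x-w)=\sum_jq_jx^j$. Then
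$$\sum_{j<n'}q_jS_{a+j}=z^a\,\beta\,{\prod_w}'(z-w/5),$$
where $\beta=z-z^{-1}$ for even $n$ and $\beta=1$ for odd $n$. This is immediate when the entries are distinct, and follows in general by continuity.

Take $z$ of largest modulus. The moduli of the Satake parameters of each $\pi_{i,5}$ have product 1, so A1) gives $|z|\ge5^{n/2-1-g}\ge\sqrt5$. The right side therefore has modulus at least $|z|^a(|z|/2)^{n'-1}$. On the other hand, $\sum|q_j||z|^j\le(2|z|)^{n'-1}$. Hence $|S_b|\ge4^{1-n}|z|^b$ for some $b=a+j$. Since $5^{n-2}/\deg(5)\ge1/2$, the lemma follows. $\square$

**Lemma 7.** *Let $d=5^b$, and let $L,L'\subset\mathbb Q^n$ lie in the genus of $L_0$. They have at most $d^{n+4}D(L,L')^{-n/2}$ common cyclic $d$-neighbors, and none if $D(L,L')>d^2$.*

*Proof.* Assume that a common neighbor exists. Then $D(L,L')\le d^2$, and $(L+L')/L$ is a 5-group generated by two elements. Work over $\mathbb Z_5$. By the Cartan decomposition,
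$$L=P\perp Q,\qquad L'=P\perp Q',$$
where $Q,Q'$ are lattices in one space $E$ of dimension 4. Put $K=P+E$. This is the dual of $P$ in the ambient space.

For a common neighbor $N$, set $N_1=(N\cap K)+P$. Its dual is $(N+P)\cap K=N_1$, so it is unimodular. As $L+N_1=(L+N)\cap K$, we have
$$D(L,N_1)=d/[N+K:K]=:e.$$
The same formula holds for $L'$. Therefore $D(L,L')\le e^2$.

Write $L+N=L+\mathbb Z_5\,u/d$ with $u\in L$. The class of $u$ modulo $dL$ determines $N$. The element $u/d$ has order $d/e$ modulo $K$, so the $P$-component of $u$ is divisible by $e$.

Let $e_0\le d$ be the least power of 5 with $e_0^2\ge D(L,L')$. Then $e_0$ divides $e$, so there are at most $d^ne_0^{4-n}$ possible classes $u$. This gives the bound. $\square$

## 6. Density and equidistribution

**6.1** *Proof of Theorem 2.* Put $D_0(\gamma)=D(L_0,\gamma L_0)$, and let $\mathcal N_0(X)$ count the $\gamma\in\mathrm O_n(\mathbb Q)$ with $D_0(\gamma)\le X$. Since $D(L_0,\mathbb Z^n)\le2$, we have $\mathcal N_0(X)\le\mathcal N(4X)$. By Theorem 3 and (1), there is $X_0=(C_0n)^{n/2}$, with $C_0$ absolute, such that
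$$\mathcal N_0(X)\le C^n\log(2X)\,\frac{X^{n-1}}m\sum_{j=0}^{\lfloor n/2\rfloor}(X_0/X)^j.\tag{9}$$

Let $d$ be a power of an admissible prime, and let $\nu_d$ be the law of the class of a uniform cyclic $d$-neighbor of $L_0$. Then
$$\nu_d/\mu=\sum_{f\in\mathcal B}\lambda_f(d)\,\overline{f(L_0)}\,f.\tag{10}$$

CASE $g>n/10$. It suffices to prove $W_g\le n^{gn/2}e^{O(n^2)}$. For the largest possible depth $g=n/2-1$, this follows from (1) and
$$\sum_f|f(L_0)|^2=m\,|\mathrm O(L_0)|\le2^n\,n!\,m.$$

Assume now $g<n/2-1$. Let $a$ be least with $5^a\ge n^{n/4}$, and let $d=5^b$ with $a\le b<a+n$. Then $d=n^{n/4}e^{O(n)}$. For $1\le X\le d^2$, (9) and (1) give $\mathcal N_0(X)\le e^{O(n^2)}X^{n/2}$.

The squared norm of $\nu_d/\mu$ equals $m\deg(d)^{-2}$ times the number of triples $(N,N',\gamma)$, where $N,N'$ are cyclic $d$-neighbors of $L_0$ and $\gamma N'=N$. For fixed $\gamma$, these triples correspond to the common neighbors of $L_0$ and $\gamma L_0$. By (10), Lemma 7 and dyadic summation,
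$$\sum_f\lambda_f(d)^2|f(L_0)|^2\le m\,d^{8-n}\sum_{D_0(\gamma)\le d^2}D_0(\gamma)^{-n/2}\le e^{O(n^2)}.$$
Sum over the $n$ values of $b$ and apply Lemma 6. We obtain
$$W_g\le16^n\,5^{2g(a+n)}e^{O(n^2)}\le n^{gn/2}e^{O(n^2)}.$$

CASE $1\le g\le n/10$. Here a loss of $e^{O(n^2)}$ is too large, so we average over primes. By the first case, we can choose $Z=(C_1n)^{n/2}\ge X_0$, with $C_1$ absolute, such that $W_h\le(2^{-n}Z)^h$ for all $h>n/10$.

Let $\mathcal P$ be the set of primes $p\equiv1\pmod 8$ in $(Z,2Z]$. By the prime number theorem for this progression, $|\mathcal P|\ge Z/(5\log Z)$. Evaluating (10) at $L_0$ gives
$$\sum_f\lambda_f(p)\,|f(L_0)|^2=\frac m{\deg(p)}\,\#\{\gamma:D_0(\gamma)=p\}.$$
Let $\tilde\lambda_f$ be the mean of $\lambda_f(p)$ over $p\in\mathcal P$. By (9),
$$\sum_f\tilde\lambda_f\,|f(L_0)|^2\le\frac{m\,\mathcal N_0(2Z)}{|\mathcal P|\,Z^{n-2}}\le C^n.$$

By Lemma 5 i), the forms of depth greater than $n/10$ contribute at most $n^2Z^{1/2}2^{-n^2/10}\le1$ in absolute value. All the other terms are nonnegative, by Lemma 5 ii). The same lemma gives $\tilde\lambda_f\ge\frac12(2Z)^{-g}$ for $f$ of depth $g$. Hence $W_g\le C^n(2Z)^g$, which is the required bound because $g\ge1$. $\square$

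**6.2** *Proof of Theorem 1.* 1) The support of $\nu$ contains at most $\prod\deg(p_i)\le d^n$ classes. Each has $\mu$-measure at most $1/m$, and $m\ge(cn)^{n^2/4}$ by (1).

2) The first inequality is Cauchy–Schwarz. For the second, put $\delta=1/\sqrt n$, and let $C_2$ be the constant of Theorem 2. Expanding $\nu/\mu$ as in (10) and using Lemma 5 iii), we get
$$\Big\|\frac\nu\mu-1\Big\|^2_{L^2(\mu)}=\sum_{f\ne1}|f(L_0)|^2\prod_i\lambda_f(p_i)^2\le\sum_{g}\Big(\frac{(C_2n)^{n/4}}{d^{1-\delta}}\Big)^{2g}.$$
The last sum has at most $n$ terms, all with $g\ge1$.

Take $C=32C_2$ and write $d=t\,(Cn)^{n/4}$ with $t\ge1$. For large $n$ we have $(Cn)^{\delta}\le2$, so the fraction is at most $2^{-n}t^{\delta-1}$. The sum is therefore at most $t^{2\delta-2}$. $\square$

**6.3** Corollary 1 is the case $d=p^k$ of Theorem 1.

*Proof of Corollary 2.* A cyclic $d$-neighbor $N$ of $\mathbb Z^n$ is determined, up to two possibilities, by $N\cap\mathbb Z^n$ ([C2], Section 1.2). This intersection is the kernel of a homomorphism $\mathbb Z^n\to\mathbb Z/d$. So at most $2Z^{n+1}$ classes have farness at most $Z$. For $Z=(cn)^{n/4}$ with $c$ small, (1) shows that their total measure is at most $2^{-n}$.

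For the upper bound, take $C$ as in Theorem 1 and choose a prime $p$ between $2^n(Cn)^{n/4}$ and twice that number. The classes containing no $p$-neighbor of $L_0$ have total measure at most
$$\|\nu_p/\mu-1\|_{L^2(\mu)}^2\le2^{-n}.$$
Every other class contains a cyclic $p$-neighbor of $\mathbb Z^n$ in the odd case, and a cyclic $2p$-neighbor in the even case. Enlarging $C$ completes the proof. $\square$
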